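\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{The 2-loop piece and the number of finite-type invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The best known upper bound for the number of independent Vassiliev invariants of degree $n$, due to Zagier, saves an exponential factor over $n!$. We show that the number is at most $n!\,\exp(-c\,n(\log n)^{1/3})$, for a constant $c>0$. The same bound holds for finite-type invariants of homology spheres, and for the target of the LMO invariant of a pair. Over an arbitrary field we obtain $n!/(\log n)^{(1-o(1))n}$. The proofs apply the calculus of 1-loop and 2-loop diagrams to many subgraphs of one large diagram at once.
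\end{abstract}

\noindent{\bf AMS Classification}\quad 57K16; 57K31, 05C30, 20C30

\noindent{\bf Keywords}\quad Vassiliev invariant, LMO invariant, Jacobi diagram, loop expansion

\setcounter{section}{-1}
\section{Introduction}

The first count one learns in the theory of finite-type invariants goes as follows. A Vassiliev invariant of degree $n$ is determined, modulo invariants of lower degree, by its values on chord diagrams with $n$ chords, and there are at most $(2n-1)!!$ of those. By Kontsevich's theorem \cite{Ko,BN} the true count for framed knots, over $\Q$, is
\[
d_n=\dim \cA_n(S^1),
\]
the dimension of the span of chord diagrams modulo the 4T relation. How fast does $d_n$ grow?

The question is as old as the subject. Chmutov and Duzhin \cite{CD} and Ng \cite{Ng} brought the bound down to about $n!$. Stoimenow \cite{St} gained a factor $1.1^n$, and Bollob\'as and Riordan \cite{BR} a factor of about $(2\log 2)^n$. Zagier \cite{Z} found the exact asymptotics of Stoimenow's spanning set, which gives
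\begin{equation}\label{zagier}
d_n\le n!\,\Big(\frac{6}{\pi^2}+o(1)\Big)^{n}.
\end{equation}
To our knowledge this has not been improved since 2001. From below, the primitive invariants are known to number at least $e^{c\sqrt n}$ \cite{Da}.

Much more is known one loop order at a time. The 1-loop diagrams are wheels. The 2-loop diagrams are theta graphs with legs, described by polynomials in three variables whose sum is zero. This is the space containing $\Theta(M,K)$, the 2-loop piece of the LMO invariant of a pair, studied by Rozansky \cite{R} and Kricker \cite{K}. For the next two loop orders see, for example, \cite{MO,Ku}.

Such results seem to have little bearing on $d_n$, since almost every diagram of degree $n$ has about $n$ loops. But a large diagram contains a great many subgraphs with one or two loops, and the low-loop calculus can be carried out inside all of them together. That is the idea of this article.

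For a finite set $X$, let $\cA_n(\star_X)$ be the rational span of the uni-trivalent diagrams with $2n$ vertices whose legs are labelled by $X$, modulo AS and IHX. Components without legs are allowed.

\begin{thm}[The Main Theorem]\label{main}
For every finite set $X$ there is a constant $c>0$ such that, for all large $n$,
\[
\dim\cA_n(\star_X)\ \le\ n!\,\exp\big(-c\,n\,(\log n)^{1/3}\big).
\]
In particular this bounds the number of independent rational Vassiliev invariants of degree at most $n$, for knots and for string links with a fixed number of strands. It also bounds the number of independent rational Ohtsuki invariants of homology spheres of degree at most $3n$.
\end{thm}

So the constant $\pi^2/6$ in Equation \ref{zagier} can be replaced by any constant, and indeed by one growing faster than every power of $\log n$. A weaker saving, still superexponential, holds with torsion included.

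\begin{thm}\label{integral}
The group $\cA_n(S^1;\Z)$ can be generated by $n!/(\log n)^{(1-o(1))n}$ elements. Hence this bounds the number of independent Vassiliev invariants of degree at most $n$ with values in any field.
\end{thm}

These theorems do not determine the order of growth. Both bounds are still of the form $(n!)^{1-o(1)}$.

Section 1, ``The 1-loop piece, many times over'', filters diagrams by the lengths of their disjoint cycles. In the graded space every chosen cycle behaves like a wheel. Section 2, ``A bound over the integers'', uses only this, and is a model for the main argument.

Section 3, ``The 2-loop piece and an exchange relation'', contains the new relation. Two nearby cycles of almost equal length can trade the edges leaving them, and the trade obeys a relation like the Garnir relation for Young tableaux. A large family of such cycles therefore spans very little. Section 4, ``Finding clusters'', shows that all but a few diagrams contain many such families. Section 5 passes from connected diagrams to invariants, and the Appendix proves two counting estimates.

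\section{The 1-loop piece, many times over}

\paragraph{Conventions}
The set $X$ is fixed. The letters $C$ and $c$ denote positive constants depending only on $X$, which may change from line to line, and $n$ is large. Graphs may have multiple edges and loop edges. We write $b(Y)$ for the first Betti number of a graph $Y$, and $\kappa(Y)$ for its number of components.

Let $\cP_n$ be the span, over $\Z$ or $\Q$ as specified, of the \emph{connected} diagrams with $2n$ vertices, modulo AS and IHX. If such a diagram $\Gamma$ has $h$ legs, then
\begin{equation}\label{euler}
b(\Gamma)=n+1-h.
\end{equation}

A \emph{cycle} is an embedded circle in a graph, and its \emph{length} is its number of vertices. At each of these vertices one half-edge is not on the cycle. We call it a \emph{spoke}. Cycles are drawn oriented, with all spokes on the left; this affects only signs.

\paragraph{The profile filtration}
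A \emph{packing} of $\Gamma$ is a set $\cC$ of pairwise disjoint cycles. Its \emph{profile} is the sequence $\mathbf p=(p_1,p_2,\ldots)$, where $p_j$ is the number of its cycles of length $j$. Profiles are ordered lexicographically. A packing of $\Gamma$ is \emph{optimal} if no packing of $\Gamma$ has a greater profile.

Let $\cG_{\mathbf p}$ be the span in $\cP_n$ of the diagrams having a packing of profile at least $\mathbf p$, modulo the span of those having a packing of greater profile. These are the graded pieces of a finite filtration of $\cP_n$. The piece $\cG_{\mathbf p}$ is spanned by the diagrams whose optimal packings have profile $\mathbf p$.

We will use the ordering in one way only.
\begin{quote}
($\dagger$)\quad Suppose $\cC$ has profile $\mathbf p$. Keep its cycles of length less than $m$, discard the rest, and add a further disjoint cycle of length less than $m$. The resulting profile is greater than $\mathbf p$.
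\end{quote}

\begin{lem}\label{wheel}
Let $\cC$ be a packing of $\Gamma$ with profile $\mathbf p$. Reordering the spokes around a cycle of $\cC$ does not change the class of $\Gamma$ in $\cG_{\mathbf p}$.
\end{lem}

\begin{proof}
By IHX, transposing two consecutive spokes changes $\Gamma$ by the diagram in which they first meet each other and then join the cycle along a single edge. There the cycle is shorter by one, and the other cycles of $\cC$ are intact. So that diagram has a packing of greater profile.
\end{proof}

This is the step behind the diagrammatic Poincar\'e--Birkhoff--Witt theorem \cite{BN}, applied to an internal cycle in place of the skeleton.

\paragraph{Counting}
To \emph{detach} a spoke is to pull it off its cycle, so that it ends at a new univalent vertex. We call that vertex an \emph{end}. A component of the resulting graph is \emph{thin} if it is a tree with at most one end.

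Suppose $Y$ is obtained from a connected diagram $\Gamma$ with $h$ legs by detaching $k$ spokes of a packing. Each detachment adds a vertex and no edge, so Equation \ref{euler} gives
\begin{equation}\label{eulerY}
b(Y)-\kappa(Y)=n-h-k.
\end{equation}
Every thin component contains a leg of $\Gamma$, so there are at most $h$ of them. Therefore
\begin{equation}\label{star}
b(Y)+k-\#\{\text{components of $Y$ that are not thin}\}\ \le\ n.
\end{equation}
This inequality survives if we discard components that are bare circles.

\begin{lem}\label{count}
\begin{enumerate}
\item There are at most $C^v v^{b}$ connected graphs of valence at most $3$ with $v$ vertices and first Betti number $b$. This remains true if vertices and edges carry labels from a set of bounded size.
\item Let $q$ be an integer with $\sqrt n\le q\le n$. Consider graphs $Y$ of valence at most $3$ and with at most $4n$ vertices, equipped with a packing and with $X$-labels on their legs. Suppose $Y$ has $k$ ends and satisfies (\ref{star}), and that all the ends and $t$ cycles of the packing are coloured from $\{1,\ldots,q\}$. For given $k$ and $t$, the number of such objects is at most
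\[
C^n\,n^n\,(q/n)^k\,q^t .
\]
\end{enumerate}
\end{lem}

The proof is in the Appendix. Since $n!\le n^n\le e^n n!$, we need not distinguish $n!$ from $n^n$.

\section{A bound over the integers}

\begin{prop}\label{connZ}
Over $\Z$, the group $\cP_n$ can be generated by $n^n/(\log n)^{(1-o(1))n}$ elements.
\end{prop}

\begin{proof}
It is enough to generate the groups $\cG_{\mathbf p}$. Put $q=\lceil n\log\log n/\log n\rceil$, so that $n^{-q}\le(\log n)^{-n}$. Let $\Gamma$ be a connected diagram with $h$ legs and an optimal packing $\cC$.

If $h\ge q$ then $b(\Gamma)\le n+1-q$. By Lemma \ref{count}(1) there are at most $C^nn^{n-q}$ such diagrams.

If $\cC$ has at least $q$ cycles, delete one edge from each, and mark the vertices and edges of the paths that remain. The result is connected, has first Betti number at most $n+1-q$, and determines $\Gamma$ up to sign. Again there are at most $C^nn^{n-q}$ possibilities.

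In the remaining case, give the cycles of $\cC$ distinct colours from $\{1,\ldots,q\}$. Detach all the spokes, give each end the colour of its cycle, and discard the bare circles. What remains is a forest $Y$, because $\cC$ is optimal. By Lemma \ref{wheel}, the coloured forest determines the profile and, up to sign, the class of $\Gamma$ in $\cG_{\mathbf p}$. By Equation \ref{eulerY} it has $k\ge n-h>n-q$ ends. Lemma \ref{count}(2), with $t=0$, bounds the number of these forests by
\[
C^nn^n(q/n)^{n-q}=n^n/(\log n)^{(1-o(1))n}.\qedhere
\]
\end{proof}

The proof plays two savings against each other. Short cycles are rare, and long cycles are symmetric. The two balance when the cycles have length around $\log n$. To do better we need relations \emph{between} cycles of moderate length.

\section{The 2-loop piece and an exchange relation}

From now on the coefficients are rational. In this section diagrams are connected and have one leg for each element of a finite set of \emph{letters}. They will later be inserted into larger diagrams.

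Let $\cS_m$ be the span, modulo AS and IHX, of those diagrams that contain a cycle of length less than $m$. For a set $A$ of letters, let $\Sym_A$ be the average over all permutations of $A$. It preserves $\cS_m$.

\paragraph{Theta graphs}
A \emph{theta diagram with $k$ hairs} is a theta graph with $k$ rooted trees, the \emph{hairs}, attached along its three edges. The leaves of the hairs are the letters.

\begin{lem}\label{theta}
Let $T$ be a theta diagram with $k$ hairs, at least $N$ of which are single letters belonging to $A$. If $2k-N<3(m-2)$, then $\Sym_AT\in\cS_m$.
\end{lem}

\begin{proof}
We use induction on $k$. If $k=0$ then $m>2$, and $T$ has a cycle of length $2$.

If $A'\subset A$ then $\Sym_A=\Sym_A\Sym_{A'}$. So we may assume that $A$ consists of exactly $N$ letters, each of which is a whole hair.

Let $\mathcal D$ be the span of the theta diagrams whose hairs are those of $T$, except that two have been joined into one. These have $k-1$ hairs, at least $N-2$ of which are single letters of $A$. As $2(k-1)-(N-2)=2k-N$, induction gives $\Sym_A\mathcal D\subset\cS_m$. Since $\Sym_A$ is idempotent, it suffices to show that $\Sym_AT\in\cS_m+\mathcal D$.

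Orient the edges $e_1,e_2,e_3$ of the theta graph from one of its vertices to the other, and attach hairs on the left. Modulo $\mathcal D$ the order of the hairs along an edge is irrelevant. By IHX at a vertex, the three ways of placing any one hair add up to zero. So placing the $k$ hairs defines a linear map from
\[
H^{\otimes k},\qquad H=\Q\langle e_1,e_2,e_3\rangle/(e_1+e_2+e_3),
\]
to diagrams modulo $\mathcal D$. The element $\Sym_AT$ is the image of a tensor in the subspace $S^NH\otimes H^{\otimes(k-N)}$.

By Pieri's rule, this subspace is a sum of representations of $GL(H)$ of the form
\[
S^\nu H\otimes{\det}^{(k-\nu)/2},\qquad \nu\ge 2N-k .
\]
Fix one summand and put $a=\lceil 2\nu/3\rceil$. Then
\begin{equation}\label{threelines}
S^\nu H=\sum_{i=1}^3e_i^{\,a}\cdot S^{\nu-a}H .
\end{equation}
Indeed, a functional killing the right-hand side is a binary form of degree $\nu$ vanishing to order $\nu-a+1$ at three distinct points, and $3(\nu-a+1)>\nu$.

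Use a basis of $H$ consisting of $e_i$ and another edge. Comparing torus weights shows that the $i$th term of Equation \ref{threelines} consists of combinations of monomial tensors in which $e_i$ occurs at least
\[
\frac{k-\nu}2+a\ \ge\ \frac k2+\frac\nu6\ \ge\ \frac{k+N}{3}
\]
times. In the corresponding diagram, the cycle formed by the other two edges carries at most $(2k-N)/3$ hairs. Its length is at most $(2k-N)/3+2<m$.
\end{proof}

\paragraph{Two cycles}
The next statement is the relation we are after.

\begin{prop}[The exchange relation]\label{exchange}
Let $E$ consist of two disjoint cycles, each of length less than $m+w$, joined by a path with at most $d$ interior vertices. Let every other half-edge at a vertex of $E$ end in a letter. If $A$ is a set of $m+4w+d$ letters on the two cycles, then
\[
\Sym_AE\in\cS_m .
\]
\end{prop}

\begin{proof}
Call the spokes off the path hairs. There are $k\le 2m+2w-4$ of them.

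It is a standard consequence of IHX that the sum of the ways of attaching a new edge to the edges leaving a subgraph is zero. Apply this to the first cycle. It moves the nearest side branch of the path off the path and onto the hairs of that cycle. In each term the number of hairs is unchanged and just one hair is altered.

After at most $d$ steps the path is a single edge. An IHX relation on that edge turns each term into a difference of two theta diagrams. Each has $k$ hairs, of which at least $N=m+4w$ are still single letters of $A$. Now $2k-N\le 3m-8$, so Lemma \ref{theta} applies.
\end{proof}

\paragraph{Many cycles}
Suppose $r$ cycles each have $f$ spokes that are free to move, and that every two of the cycles satisfy an exchange relation. Here is the resulting linear algebra.

Put $k=rf$, and let $\Pi$ be the set of maps $x\colon\{1,\ldots,k\}\to\{1,\ldots,r\}$ whose fibres all have size $f$. Let $V(r,f,S)$ be the quotient of $\Q\Pi$ by the elements $\Sym_Ax$, where $A$ has $f+S$ elements and $x$ takes at most two values on $A$. The set $\Pi$ has about $r^k$ elements. The quotient is much smaller.

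\begin{lem}\label{small}
If $S^2+S\le f/2$ and $r\ge(10f)^{60}$, then $\dim V(r,f,S)\le r^{0.95k}$.
\end{lem}

\begin{proof}
We use standard facts about the symmetric group $\mathfrak S_k$ \cite{J}. Let $W$ be the real dual of $V(r,f,S)$. It is an $\mathfrak S_k$-invariant space of functions on $\Pi$. For $i<j$ define a self-adjoint operator on functions by
\[
(\Omega_{ij}F)(x)=\sum_{x(a)=i,\ x(b)=j}F\big(x\circ(a\,b)\big).
\]

Fix the fibres of $x$ other than the $i$th and $j$th. Then $F$ becomes a function on the $f$-element subsets of a set of size $2f$. Under $\mathfrak S_{2f}$ these functions decompose as the sum of the irreducibles $(f+s,f-s)$ for $0\le s\le f$, each occurring once. On the $s$th summand $\Omega_{ij}$ acts by $s^2+s-f$; these are the eigenvalues of the Bernoulli--Laplace model \cite{DS}.

By Young's rule, the summands with $s\ge S$ contain nonzero vectors fixed by the permutations of a set of size $f+S$. So $F\in W$ has no component in them, and
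\[
\langle\Omega_{ij}F,F\rangle\le-\tfrac f2\,\|F\|^2\qquad(F\in W).
\]

The sum of all transpositions of $\mathfrak S_k$ acts as $r\binom f2+\sum_{i<j}\Omega_{ij}$. On the irreducible representation $\lambda$ it acts by $\operatorname{ct}(\lambda)$, the sum over the boxes of $\lambda$ of the column index minus the row index. Hence every $\lambda$ occurring in $W$ has
\[
\operatorname{ct}(\lambda)\ \le\ r\binom f2-\binom r2\frac f2\ \le\ -\frac{kr}5 .
\]

Such a $\lambda$ has at most $r$ rows. Let $k'$ be the number of its boxes lying in columns of height greater than $r/10$. These boxes contribute at least $-r$ each to $\operatorname{ct}(\lambda)$, and the others at least $-r/10$ each. So $k'\ge k/10$.

There are at most $10f$ tall columns, so they have at most $(10f)^{k'}$ standard fillings. The other columns form a Young diagram with at most $\sqrt{(k-k')!}$ standard fillings. Thus
\[
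\dim\lambda\le 2^k(10f)^k\,k^{0.45k}.
\]
Finally, $W$ embeds in the regular representation, and there are at most $2^k$ partitions of $k$. Therefore
\[
\dim W\le 2^k\max(\dim\lambda)^2\le\big(800f^2(rf)^{0.9}\big)^k\le r^{0.95k}.\qedhere
\]
\end{proof}

\section{Finding clusters}

We can now prove the Main Theorem for connected diagrams.

\begin{thm}\label{connQ}
Over $\Q$, and for large $n$, we have $\dim\cP_n\le n^n\exp(-c\,n(\log n)^{1/3})$.
\end{thm}

The parameters are
\[
D=\lceil(\log n)^{1/3}\rceil,\qquad M=10^5D^2,\qquad \Lambda=200\log n,\qquad w=1000,
\]
\[
r=1+4+\cdots+4^D .
\]
The exponent $1/3$ arises as follows. Cycles of length at most $M$ are rare, which saves about $(\log n)/M$ per vertex in the exponent. For longer cycles, Lemma \ref{small} allows exchange relations over distances up to about $\sqrt M$. This reaches $e^{c\sqrt M}$ other cycles, and saves about $\sqrt M$. The two savings agree when $M$ is about $(\log n)^{2/3}$.

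\begin{proof}
For each connected diagram $\Gamma$ choose an optimal packing $\cC$. Call a cycle of $\cC$ \emph{short} if its length is at most $M$, and \emph{medium} if its length lies in $(M,\Lambda]$. Mark the edges of the medium cycles.

\paragraph{Step 1: rare diagrams.}
We use the greedy construction of a sparse spanner \cite{ADDJS}. Start with all the vertices and the marked edges, and examine the unmarked edges one at a time. \emph{Reject} an edge if, together with the edges kept so far, it closes a cycle having at most $M$ unmarked edges. Otherwise keep it.

Let $\rho$ be the number of rejected edges, and let $\Gamma'$ be the graph that is kept. It is connected, and $b(\Gamma')=b(\Gamma)-\rho$. Every cycle of $\Gamma'$ other than a medium cycle has more than $M$ unmarked edges.

Call $\Gamma$ \emph{rare} if $b(\Gamma)\le n/2$ or $\rho\ge n/(100M)$. By Lemma \ref{count}(1), at most $C^nn^{n/2}$ diagrams satisfy the first condition.

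For the second, there are at most $C^nn^{n-\rho}$ possibilities for the marked graph $\Gamma'$. There are at most $C^n$ ways to choose, as an unordered collection, one endpoint of each rejected edge. The other endpoint is reached in $\Gamma'$ by a path with fewer than $M$ unmarked edges. This leaves at most $(3\Lambda)^{M+1}\le\sqrt n$ choices for it. So, up to sign, the number of rare diagrams is at most
\begin{equation}\label{rare}
C^nn^{n/2}+C^nn^{\,n-n/(200M)}\ \le\ n^n\exp\big(-c\,n(\log n)^{1/3}\big).
\end{equation}

From now on $\Gamma$ is not rare. Every short cycle contains a rejected edge, so the short cycles have total length at most $M\rho\le n/100$.

\paragraph{Step 2: the complement of the cycles is nearly a forest.}
Let $Z$ be obtained from $\Gamma$ by deleting the vertices of the short and medium cycles. By ($\dagger$) and optimality, $Z$ has no cycle of length at most $\Lambda$. We claim that $b(Z)\le n/20$. The argument is in the style of Erd\H os and P\'osa \cite{EP}.

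Repeatedly delete a vertex of valence at most $1$, or a string of $40$ consecutive vertices of valence $2$. The first move preserves $b$. The second lowers it by at most $1$, and is made at most $n/20$ times.

Suppose a nonempty graph were left. In it, non-backtracking walks would branch at least once every $40$ steps. Two walks from the same vertex would then meet, giving a cycle of length at most $80(\log_2(2n)+1)<\Lambda$. So nothing is left, and the claim follows.

\paragraph{Step 3: connectors.}
Let $Z_1$ be obtained from $\Gamma$ by deleting only the \emph{edges} of the short and medium cycles. Let $s$ be the total length of those cycles. Then $b(Z_1)=b(Z)$, and the Euler characteristic gives
\[
s-\kappa(Z_1)=b(\Gamma)-1-b(Z_1)\ \ge\ \frac n2-1-\frac n{20}.
\]
Delete the rejected edges from $Z_1$ to obtain $Z_2$. This adds at most $n/100$ components. Call the vertices of the medium cycles \emph{terminals}. They have valence at most $1$ in $Z_2$, and there are at least $s-n/100$ of them. So the number of terminals exceeds $\kappa(Z_2)$ by at least $n/4$.

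In a connected graph with $u$ terminals, one can join $\lfloor u/2\rfloor$ disjoint pairs of them by edge-disjoint paths. (In a spanning tree, take a pairing of least total length.) Since valences are at most $3$, our paths are then vertex-disjoint. So $Z_2$ contains at least $n/8$ disjoint paths between terminals.

These paths have at most $3n$ edges in total. Hence at least $n/16$ of them have at most $48$ edges each. We call those \emph{connectors}.

Let $G$ be the graph whose vertices are the medium cycles and whose edges are the connectors. A cycle of length $j$ in $G$ gives a cycle of $\Gamma'$ with between $1$ and $48j$ unmarked edges. So the girth of $G$ exceeds $M/48$, and in particular exceeds $4D$.

\paragraph{Step 4: clusters.}
Direct each connector from the shorter of its two cycles to the longer, breaking ties arbitrarily. Choosing a set $U$ of medium cycles at random, we can arrange that at least $n/64$ connectors start in $U$ and finish outside $U$. Keep only those connectors. Call the medium cycles outside $U$ \emph{hubs}.

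Divide the possible lengths into \emph{windows} $[jw,(j+1)w)$. Replace each hub by one copy for each window whose lower endpoint is at most the length of that hub. Attach each connector to the copy corresponding to the window of the cycle where it starts.

This gives a bipartite graph $G'$ of girth greater than $4D$, with at least $n/64$ edges. Its number of vertices is at most
\[
\frac{2n}{w}+\frac{4n}{M}\le\frac n{400}.
\]
Each connected subgraph of $G'$ involves a single window.

As long as $G'$ has at least $n/128$ edges, it has a subgraph of minimum valence at least $3$. By the girth bound, it then contains a complete binary tree of depth $2D$ rooted in $U$. The $r$ vertices of this tree that belong to $U$ will be called a \emph{cluster}. Delete them from $G'$, together with all their edges, and repeat.

We end up with disjoint clusters. More than $n/128$ edges have been deleted, so the cycles in the clusters have total length more than $n/128$. A cluster with window $[m,m+w)$ has $M-w<m\le\Lambda$, and has the following properties.
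\begin{enumerate}
\item At most three spokes of each of its cycles are used by connectors in the chosen trees. (The other trees do not touch these cycles.)
\item Any two of its cycles are joined by a chain of at most $4D$ connectors of its tree. The intermediate cycles of the chain are distinct, and have length at least $m$.
\end{enumerate}

On each cycle of the cluster choose $f=m-3$ spokes not used by the trees, and call them \emph{free}. Let $k$ be the total number of free spokes in all clusters, and $t$ the total number of cycles in all clusters. Then
\begin{equation}\label{kt}
k\ge n/256,\qquad t\le 2k/M .
\end{equation}

\paragraph{Step 5: the span of a type.}
There are at most $q=\lfloor n/r\rfloor$ clusters, and $\sqrt n\le q\le n$. Give the clusters distinct colours from $\{1,\ldots,q\}$. Detach the free spokes, and give each end the colour of its cluster. The resulting graph $Y$, with its packing and colours, is the \emph{type} of $\Gamma$. It determines the profile $\mathbf p$.

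A \emph{refilling} of $Y$ attaches the ends of each colour, bijectively, to the vacated vertices on the cycles of that colour. The trees are untouched, so a refilling is connected. It has a packing of profile $\mathbf p$. Every diagram of type $Y$ is a refilling, up to sign. We claim that
\begin{equation}\label{type}
\text{the refillings of $Y$ span a subspace of $\cG_{\mathbf p}$ of dimension at most } r^{0.95k}.
\end{equation}

By Lemma \ref{wheel}, the class of a refilling depends only on which cycle each end goes to. So we have a linear map to $\cG_{\mathbf p}$ from a tensor product of spaces $\Q\Pi$, one for each cluster.

Take two cycles of one cluster, and the chain joining them. By Lemma \ref{wheel} again, we may make the entry and exit spokes consecutive on each intermediate cycle. The chain then becomes a path with at most $d=200D$ interior vertices. The two cycles and this path are disjoint from all cycles of $\cC$ of length less than $m$.

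Apply Proposition \ref{exchange} to this subgraph, with $A$ any set of $m+4w+d$ free spokes on the two cycles. It expresses the symmetrisation over $A$ as a combination of diagrams with a new cycle of length less than $m$. The cycles of $\cC$ of length less than $m$ are still present, and are disjoint from the new one. By ($\dagger$), the symmetrisation vanishes in $\cG_{\mathbf p}$.

This holds however the other clusters are refilled. So our map factors through the tensor product of the spaces $V(r,f,S)$, where $S=4w+200D+3$. For large $n$ we have
\[
S^2+S\le(202D)^2\le f/2,\qquad r\ge4^D\ge(10\Lambda)^{60}\ge(10f)^{60}.
\]
Lemma \ref{small}, applied to each factor, proves (\ref{type}).

\paragraph{Step 6: the sum over types.}
By Lemma \ref{count}(2) and (\ref{type}), the types with given $k$ and $t$ contribute at most
\[
C^nn^n\,(q/n)^k\,q^t\,r^{0.95k}\ \le\ C^nn^n\,r^{-0.05k}\,n^{2k/M}
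\]
to $\sum_{\mathbf p}\dim\cG_{\mathbf p}$. Now $r\ge4^D$, and $n^{2/M}\le\exp(2D/10^5)$ because $\log n\le D^3$. So by (\ref{kt}) the contribution is at most
\[
C^nn^n e^{-0.06Dk}\ \le\ C^nn^ne^{-cDn}.
\]
Sum over $k$ and $t$, and add the rare diagrams (\ref{rare}). Since $D\to\infty$, the factor $C^n$ is absorbed by decreasing $c$.
\end{proof}

\section{From connected diagrams to invariants}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\psi(x)=\log x-c(\log x)^{1/3}$. By Theorem \ref{connQ}, $\dim\cP_j\le C^je^{j\psi(j)}$ for all $j\ge1$. For large $n$ we have $\psi(j)\le\psi(n)$ whenever $1\le j\le n$.

The space $\cA_n(\star_X)$ is spanned by products of connected diagrams, whose degrees form one of at most $2^n$ compositions of $n$. So its dimension is at most $(2C)^ne^{n\psi(n)}$. This gives the stated bound after decreasing $c$. The same estimate bounds the sum of the dimensions in degrees at most $n$.

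Vassiliev invariants of knots or string links of degree $n$, modulo lower degree, inject into the dual of the corresponding space of chord diagrams. By \cite{BN} that space is the summand of $\cA_n(\star_X)$ in which every component has a leg, where $X$ is the set of strands. By Le's theorem \cite{Le}, Ohtsuki invariants of degree $3n$, modulo lower degree, are dual to the summand with no legs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
The group $\cA_n(S^1;\Z)$ is generated by Jacobi diagrams on the circle, and the STU, AS and IHX relations hold in it \cite{BN}. Filter it by the number of vertices on the circle. By STU, their order is irrelevant in the graded group. So the graded group is a quotient of the integral span of uni-trivalent diagrams modulo AS and IHX.

Fix $\varepsilon>0$. Repeat the previous argument, counting generators in place of dimensions, with Proposition \ref{connZ} and $\psi(x)=\log x-(1-\varepsilon)\log\log(x+2)$.
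\end{proof}

Two remarks:

(1) The space in which the LMO invariant \cite{LMO} of a pair $(M,K)$ takes its values is the case where $X$ has one element. So the Main Theorem bounds the information carried by that invariant in degree $n$, with all loop orders taken together.

(2) The connected diagrams with $g$ loops and no legs give the top-degree part of the cohomology of Kontsevich's commutative graph complex. Borinsky's asymptotics for the Euler characteristic \cite{Bo} show that the total dimension is at least $g!/C^g$ for large even $g$. By Theorem \ref{connQ}, trivalent graphs account for only a superexponentially small share of this.

The argument stops at the exponent $1/3$ because each vertex of the joining path costs one letter in Proposition \ref{exchange}. A relation whose cost did not grow with distance would reach clusters of polynomial size. This suggests the next step.

\medskip
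{\bf Problem:} Is there an $\varepsilon>0$ such that $d_n\le(n!)^{1-\varepsilon}$ for all large $n$?

\section*{Appendix: Counting graphs}

\begin{proof}[Proof of Lemma \ref{count}]
(1) Choose a spanning tree and draw it as a rooted plane tree; there are at most $4^v$ possibilities. Record the number of further half-edges at each vertex, in at most $4^v$ ways. These $2b\le3v$ half-edges can be paired in at most $(2b)^b\le C^vv^b$ ways. Labels from a bounded set cost another factor $C^v$.

(2) A graph $Y$ is a multiset of connected components. Consider a possible component $K$ with $v\le4n$ vertices, $e$ ends and $u$ coloured cycles. By (1), there are at most $C^vn^{b(K)}q^{e+u}$ such components for given values of $v$, $b(K)$, $e$ and $u$. For a small constant $0<\theta\le1/2$, give $K$ the weight
\[
\omega(K)=\theta^{\,v}\,n^{-b(K)}\,q^{-e-u}\cdot
\begin{cases}1&\text{if $K$ is thin,}\\ n&\text{otherwise.}\end{cases}
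\]
Each of $b(K)$, $e$ and $u$ is at most $2v$. So if $\theta$ is small enough, then $\sum_K\omega(K)\le n$.

If $K$ is not thin, then $b(K)\ge1$ or $e\ge2$. Since $q^2\ge n$, it follows that $\omega(K)\le1/2$ for every $K$. Weigh a multiset by the product of the weights of its members. The total weight of all multisets is then
\[
\prod_K\big(1-\omega(K)\big)^{-1}\le e^{2n}.
\]
On the other hand, by (\ref{star}), each graph being counted has weight at least $\theta^{4n}\,n^{-(n-k)}\,q^{-k-t}$. Dividing gives the bound.
\end{proof}

\end{document}
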